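# Embedded minimal surfaces that are quasicrystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct connected, properly embedded minimal surfaces in $\mathbb R^3$ with bounded curvature that are octagonal, decagonal and dodecagonal quasicrystals. They are repetitive, have pure point diffraction, and have a rotational symmetry that no triply periodic surface can have.

## 1. Introduction

Triply periodic minimal surfaces are the standard models of crystalline interfaces. Do they have quasicrystalline analogues? The question goes back at least to Sheng and Elser [SE] in the physics literature. The best previous theorems known to me are the following.

- Mazet and Traizet [MT], motivated by Penrose tilings and quasicrystals, built a recurrent non-periodic embedded minimal surface in $\mathbb R^2\times\mathbb S^1$. Morabito and Traizet [MoT] built such surfaces in $\mathbb R^3$. Chen and Traizet [CT1] stacked doubly periodic layers in arbitrary order. In all these examples the aperiodicity is one-dimensional, coded by a sequence.
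- Chen and Traizet [CT2, §1] state an informal principle for desingularizing $G\times\mathbb R$, where $G$ is a balanced planar graph that is finite, periodic, or infinite and aperiodic. Proofs exist in the finite [T] and periodic [Y, CT2] settings.

To my knowledge, no embedded minimal surface has been proved to be quasi-periodic with a non-crystallographic symmetry. We obtain all three classical types of axial quasicrystal.

**Theorem.** *Let $N\in\{8,10,12\}$. There is a connected, properly embedded minimal surface $M\subset\mathbb R^3$, without boundary and with bounded curvature, with the following properties.*

**(a) Symmetry.** *$M$ is invariant under the rotation of order $N$ about the $x_3$-axis and under reflection in the planes $x_3\in\pi\mathbb Z$. Every translation preserving $M$ is vertical.*

**(b) Repetitivity.** *Given any neighbourhood of $M$ for smooth convergence on compact sets, every sufficiently large ball contains an $x$ such that $M-x$ lies in that neighbourhood. In particular, $M$ meets every sufficiently large ball.*

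**(c) Quasi-periodicity.** *There is a subgroup $\mathcal F\cong\mathbb Z^5$ of $\mathbb R^3$ with the following property. For $\varphi\in C_c(\mathbb R^3)$ put $h(x)=\int_{M-x}\varphi\,dA$. For each $\epsilon>0$ there are trigonometric polynomials $P_-\le h\le P_+$, with frequencies in $\mathcal F$, such that $P_+-P_-$ has mean less than $\epsilon$. For suitable $\varphi$, the horizontal frequencies of $h$ generate a group of rank four.*

By (c), each $h$ has autocorrelation $\sum_{k\in\mathcal F}|\hat h(k)|^2e^{ik\cdot x}$. In other words, the area measure of $M$ has pure point diffraction. The icosahedral case is not treated here.

**Method.** The starting point is Mazet's way of adding a handle [M]. He takes a maximal graph lying in a slab, with a point singularity on a face of the slab. On the associated minimal surface this point becomes a closed convex symmetry curve, and reflection produces a handle. The vertical period vanishes automatically, and central symmetry kills the horizontal one.

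We use one such singularity for each face of a quasi-periodic line arrangement. We describe the maximal surface by Weierstrass data, joining Jenkins–Serrin pieces by Traizet's node-opening method [T].

The horizontal periods now form an elliptic system on an infinite planar graph, and this system has small divisors. Overcoming them is the main new step (Proposition 5). Central symmetry is again essential, through a cancellation at low frequencies. Our arrangements are variants of Ammann bars; see [BG] for background on cut-and-project sets.

## 2. The line arrangements

Let $\zeta=e^{2\pi i/N}$ and $\vartheta=\zeta+\bar\zeta$. Put $O_0=\mathbb Z[\vartheta]$, a real quadratic ring, and $O=\mathbb Z[\zeta]=O_0\oplus O_0\zeta$. Let $*$ be the Galois automorphism $\zeta\mapsto\zeta^3$ if $N=8,10$, and $\zeta\mapsto\zeta^5$ if $N=12$.

The map $x\mapsto(x,x^*)$ embeds $O$ in $\mathbb C^2$ and $O_0$ in $\mathbb R^2$ as lattices, with dense projections to the factors. Nonzero points $(x,x')$ of these lattices and of their duals satisfy $|x||x'|\ge c$. Rescaling by units shows that every axis-parallel rectangle of large enough area meets $O_0\subset\mathbb R^2$.

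Let $y_1,\dots,y_N$ be the vectors $\zeta^m$ and $(1+\zeta)\zeta^m$, for $0\le m<N/2$. They are pairwise non-parallel. Define real linear forms
$$\ell_j(x)=\frac{\operatorname{Im}(\bar y_jx)}{\operatorname{Im}\zeta},\qquad \ell_j^*(x)=\frac{\operatorname{Im}(\overline{y_j^*}x)}{\operatorname{Im}\zeta^*}.$$
Then $\ell_j(O)=O_0$, and $\ell_j(x)^*=\ell_j^*(x^*)$ for $x\in O$.

Choose $w_j\in\frac12+O_0$ close to $\|\ell_j^*\|$ and constant on each of the two rotation orbits. The polygon $\Omega=\bigcap_j\{|\ell_j^*|<w_j\}$ then has a side on each of the $2N$ lines $\ell_j^*=\pm w_j$. Write $2w_j=m_j^*$ with $m_j\in O_0$.

For $\omega=(a,b)\in\mathbb T=\mathbb C^2/O$, let $G_\omega$ be the plane graph formed by the lines
$$\{x:\ell_j(x+a)=\lambda\},\qquad \lambda\in O_0,\quad|\lambda^*-\ell_j^*(b)|<w_j .$$
In each family the gaps between lines are bounded above and below. Put $\omega+x=(a+x,b)$ and $\zeta\omega=(\zeta a,\zeta^*b)$. Then $G_{\omega+x}=G_\omega-x$ and $G_{\zeta\omega}=\zeta G_\omega$.

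Call $\omega$ *regular* if $\ell_j^*(b)\notin\frac12+O_0$ for all $j$. The regular points form an invariant set of full measure, which contains $0$.

Throughout, $c,C$ are positive constants, $r_0$ is a large constant, and $B_r$ is the disc of radius $r$ about $0$.

### Fields and cells

Let $\Xi$ be the set of regular $\omega$ for which $0$ is a vertex of $G_\omega$. For such $\omega$, two of the numbers $\ell_j(a)$ lie in $O_0$. So $a$ may be taken in a fixed finite subset of $\mathbb Q(\zeta)$, and then $b$ is bounded.

Give $\Xi$ Lebesgue measure in $b$. With suitable normalization, Fubini's theorem gives
$$\int_{\mathbb T}\sum_{v}g(\omega+v,-v)\,d\omega=\int_\Xi\int_{\mathbb C}g(\omega,x)\,dx\,d\omega, \tag{1}$$
where $v$ runs over the vertices of $G_\omega$. The partial translations $\omega\mapsto\omega+v$ of $\Xi$ preserve measure. Hence, for $g\ge0$ and $R\ge r_0$,
$$cR^2\int_\Xi g\le\int_\Xi\sum_{v\in B_R}g(\omega+v)\,d\omega\le CR^2\int_\Xi g. \tag{2}$$

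A *field* is a function $g$ on $\Xi$ with values in a Hilbert space, which may depend on the edges at $0$. Its value at a vertex $v$ of $G_\omega$ is $g(\omega+v)$. A function of oriented edges is treated as a field by listing its values on outgoing edges. We write $\|\cdot\|$ for $L^2$ norms.

The *$r$-patch* of $\omega$ is the set of lines of $G_\omega$ meeting $B_r$. An *$r$-cell* is the set of all $\omega\in\Xi$ with a given $r$-patch. A field is *$r$-local* if it is constant on $r$-cells. Let $E_r$ denote averaging over $r$-cells, and put
$$\delta_r(g)=\|g-E_rg\|,\qquad |g|_\beta=\|g\|+\sup_{r\ge r_0}r^\beta\delta_r(g).$$

**Lemma 1.** *For $r\ge r_0$ there are finitely many $r$-cells. Each is the regular part of a convex polygon in a plane $\{a\}\times\mathbb C$, of diameter at most $C/r$ and area at least $c/r^2$. Its sides lie on lines*
$$\ell_j^*(b)=\lambda^*\pm w_j,\qquad \lambda\in O_0,\quad|\lambda|\le Cr. \tag{3}$$
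*If $g$ is $r$-local, then $\sum_{v\in B_r}|g(\omega+v)|^2\le Cr^2\|g\|^2$ for every $\omega\in\Xi$.*

*Proof.* The patch determines $a$. It involves only the finitely many $\lambda$ with $|\lambda|\le Cr$ and $|\lambda^*|\le C$. Each line that is present confines $\ell_j^*(b)$ to an interval of length $2w_j$, and each absent line excludes such an interval. Some line of each family is present, so the allowed values form an interval. This gives convexity and (3).

The numbers $\lambda^*$ with $|\lambda|\le cr$ are $C/r$-dense in $\mathbb R$, which bounds the diameter.

The corners have the form $x^*$ with $x\in D^{-1}O$ and $|x|\le Cr$, for a fixed integer $D$. A triangle of corners therefore has area equal to a constant times $|\lambda^*|$, where $0\ne\lambda\in O_0$ and $|\lambda|\le Cr^2$. This is at least $c/r^2$.

If two distinct vertices have the same $2r$-patch, their difference $x$ lies in $O$ and $|x^*|\le C/r$. So $|x|\ge cr$. It follows that, for a $2r$-cell $K$, the sets $K+v$ with $v$ a vertex in $B_r$ have bounded overlap. The sum in the statement is constant on $K$, and integrating it over $K$ gives the last claim. ∎

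Apply the last claim to the terms $(E_{2^{n+1}r}-E_{2^nr})g$ and sum over $n\ge0$. This gives
$$\Big(\sum_{v\in B_r}|g-E_rg|^2(\omega+v)\Big)^{1/2}\le Cr^{-1/2}|g|_{3/2}. \tag{4}$$
So a field with $|g|_{3/2}<\infty$ has a representative that is continuous on $\Xi$ and satisfies $\sup|g|\le C|g|_{3/2}$. We always use this representative. Identities between such fields that hold almost everywhere then hold everywhere.

### Counting lines

Let $\mu_j$ be length measure on the lines of family $j$, and let $\tau_j=y_j/|y_j|$. Write $\partial_j$ and $\partial_j^\perp$ for the derivatives along $\tau_j$ and $i\tau_j$. The next lemma is the classical bounded remainder property of Hecke and Kesten.

**Lemma 2.** *There are constants $\rho_j>0$ and bounded functions $q_j$ on $\mathbb T$ such that, along each regular orbit,*
$$\mu_j=\rho_j+\partial_j^\perp q_j,\qquad\partial_jq_j=0.$$
*For almost every $x$ in the Voronoi cell of the vertex $0$, the function $q_j(\omega+x)$ is affine in $b$ on each $r_0$-cell, with fixed slope.*

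*Proof.* In $\mathbb R^2$ take the vertical segments $\{\lambda\}\times[\lambda^*-w_j,\lambda^*+w_j]$, $\lambda\in O_0$. The top of segment $\lambda$ is level with the bottom of segment $\lambda+m_j$. Join them horizontally. The result is a locally finite, lattice-invariant 1-cycle.

Let $n_j$ be an integer-valued function whose jumps are given by this cycle, increasing from left to right. A lattice translation changes $n_j$ by a constant integer. So $n_j$ is a linear function plus a bounded periodic one. Take for $q_j$ a suitable multiple of the periodic part, evaluated at $(\ell_j(a),\ell_j^*(b))$. The last claim holds because crossing a horizontal segment changes the $r_0$-patch. ∎

The parity of $\sum_jn_j(\ell_j(a+x),\ell_j^*(b))$ colours the faces with $0$ and $1$, and adjacent faces get different colours. This colouring depends only on the class of $(a,b)$ in $\mathbb T'=\mathbb C^2/2O$.

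### Low frequencies

The characters of $\mathbb T$ are $\chi_k(a,b)=e^{i(k\cdot a+k'\cdot b)}$, and $k$ determines $k'$. For a scalar field put
$$\hat g(k)=\int_\Xi g\bar\chi_k,\qquad [g]_R^2=\sum_{0<|k|\le1/R}|\hat g(k)|^2 .$$
We use the same notation for functions and measures on $\mathbb T$.

**Lemma 3.** *For $R\ge1$ we have $[g]_R\le C\|g\|$ and $[g]_R\le CR^{-1/2}|g|_1$. If $g(-\omega)=g(\omega)$, then $[g]_R\le CR^{-3/2}|g|_{3/2}$.*

*Proof.* For the first bound, convolve $\sum_vg(\omega+v)\delta_v$ with a small bump, and use (1) and Parseval's identity.

For the others, decompose $g$ into $E_{r_0}g$, dyadic differences $(E_{2r}-E_r)g$ with $2r\le R$, and a remainder. The first bound handles the remainder. So it suffices to prove, for $r$-local $g$ and $r\le R$, that
$$[g]_R\le C(r/R)\|g\|,\qquad\text{and}\qquad [g]_R\le C(r/R)^2\|g\|\ \text{ if $g$ is even}. \tag{5}$$

The divergence theorem on each cell gives
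$$|\hat g(k)|\le\frac1{|k'|}\sum_j|I_j(k)|,\qquad I_j(k)=\sum_{(K,\sigma)}\pm g(K)\int_\sigma\bar\chi_k .$$
Here $K$ runs over the $r$-cells, $\sigma$ runs over the sides of $K$ parallel to $y_j^*$, and the sign records the outer normal.

By Lemma 1, $\sum_K|g(K)|\le Cr^2\|g\|$ and $|\sigma|\le C/r$. The points $k'$ with $|k|\le1/R$ are $cR$-separated. The pair $(k\cdot y_j,k'\cdot y_j^*)$ lies in the dual lattice of $O_0$, and we distinguish two cases.

*The pair is nonzero.* Then $|k'\cdot y_j^*|\ge cR$ and $|I_j(k)|\le Cr^2\|g\|/|k'\cdot y_j^*|$. By separation,
$$\sum|k'|^{-2}|k'\cdot y_j^*|^{-2}\le CR^{-4}.$$
These terms contribute at most $C(r/R)^2\|g\|$ to $[g]_R$.

*The pair is zero.* These $k'$ lie on a line, so $\sum|k'|^{-2}\le CR^{-2}$. The trivial bound $|I_j|\le Cr\|g\|$ now gives the first half of (5).

In this case $\chi_k=\exp i(\kappa\ell_j(a)+\kappa'\ell_j^*(b))$, where $|\kappa|\le C/R$ and $\kappa\lambda+\kappa'\lambda^*\in2\pi\mathbb Z$ for all $\lambda\in O_0$. On a side (3),
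$$\chi_k=e^{i\kappa(\ell_j(a)-\lambda\mp m_j/2)}\;e^{\pm i(\kappa m_j+\kappa'm_j^*)/2}.$$
The first factor is $1+O(r/R)$. The second is $1$ or $-1$, and is the same for all sides.

If $g$ is even, then $\sum\pm g(K)|\sigma|=0$, because $\omega\mapsto-\omega$ reverses outer normals. Hence $|I_j|\le C(r^2/R)\|g\|$, which gives the second half of (5). ∎

### Rigidity

Identify an oriented edge $e$ from $v$ to $v'$ with the vector $v'-v$. Let $\bar e$ be the reversed edge, $\tau_e=e/|e|$, and $P_e$ the orthogonal projection onto $e^\perp$.

For a $\mathbb C$-valued function $\psi$ on vertices put $d\psi(e)=\psi(v')-\psi(v)$. Triangulate each face from the average of its vertices, and give that point the average of the values. Let $\tilde\psi$ be the resulting piecewise affine extension.

**Lemma 4.** *If $\psi$ is finitely supported, then $\sum_e|d\psi(e)|^2\le C\sum_e|P_ed\psi(e)|^2$. If $\psi$ is an $L^2$ field, then $\|d\psi\|\le C\|Pd\psi\|$.*

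*Proof.* Call $\psi$ a *flex* if $Pd\psi=0$. This means that $\ell_j(\psi)$ is constant along each line of family $j$.

Consider any limit of regular arrangements, translated so that $a=0$. It contains the *interior* lines, for which $|\lambda^*-\ell_j^*(b)|<w_j$, and possibly some lines for which equality holds. We claim that every flex of it is a homothety $x\mapsto\alpha x+\alpha'$ with $\alpha$ real.

Lines of all families pass through each point of $S=\{x\in O:x^*-b\in\Omega\}$. Fix $x_0\in S$. Consider $x_1,x_2,s\in O_0$ whose conjugates are small compared with $\operatorname{dist}(x_0^*-b,\partial\Omega)$.

- The directions $1$ and $\zeta$ give $\psi(x_0+x_1+x_2\zeta)-\psi(x_0)=h_1(x_1)+h_2(x_2)\zeta$, with $h_1,h_2$ real.
- The direction $1+\zeta$ gives $h_1(x_1+s)-h_1(x_1)=h_2(x_2+s)-h_2(x_2)$. So $h_1=h_2=:h$, and $h$ is additive on such elements.
- The direction $\zeta^2=-1+\vartheta\zeta$ gives $h(\vartheta s)=\vartheta h(s)$.

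Take a unit $\epsilon$ with $|\epsilon^*|$ very small. Each such $s$ is a sum of terms $\pm\epsilon$ and $\pm\vartheta\epsilon$. The terms can be ordered so that all partial sums have small conjugates. Hence $h(s)=s\,h(\epsilon)/\epsilon$.

Thus $\psi|_S$ is a homothety locally in the variable $x^*$. Since $\Omega$ is connected, it is a single homothety, which we subtract.

Every interior line meets $S$, so the normal component of $\psi$ vanishes on it. Every other line contains an $x\in O$ with $x^*-b$ inside a side of $\Omega$. Interior lines of all the other families pass through $x$, so $\psi(x)=0$. The normal component therefore vanishes on every line. So $\psi=0$, which proves the claim.

Next we show that, for $r_0$ large, a flex defined on $B_{r_0}$ is a homothety on the faces at the vertex $0$. Otherwise there are counterexamples on balls of radius tending to infinity. Pass to a limit arrangement. For fixed $m$, the restrictions to $B_m$ of flexes on $B_n$ form a decreasing sequence of finite-dimensional spaces, which stabilizes. The restriction maps between the stable spaces are onto. So some counterexample extends from the faces at $0$ to a global flex, contradicting the claim.

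Homotheties are holomorphic, and there are finitely many patches of each size. Linear algebra therefore gives
$$|\bar\partial\tilde\psi(x)|\le C\sum_{\operatorname{dist}(e,x)\le C}|P_ed\psi(e)|.$$
In both settings of the lemma, $\partial\tilde\psi$ and $\bar\partial\tilde\psi$ have equal $L^2$ norms by Parseval's identity. The result follows. ∎

## 3. The linearized period problem

Let $\mathcal P$ be the $L^2$ closure of $\{d\psi:\psi\in L^2(\Xi,\mathbb C)\}$. Let $\operatorname{div}$ denote the sum over outgoing edges. A field is *equivariant* if it commutes with rotation by $\zeta$.

**Proposition 5.** *Let $F$ be a $\mathbb C$-valued $L^2$ edge field with $F(\bar e)=-F(e)$. There is a unique $\eta\in\mathcal P$ with*
$$\operatorname{div}\big(|e|^{-1}P_e\eta(e)-F(e)\big)=0, \tag{6}$$
*and $\|\eta\|\le C\|F\|$. If $F$ is equivariant and $|F|_{3/2}<\infty$, then $\eta=du$ for a continuous equivariant field $u$, and*
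$$|\eta|_{3/2}+\sup|u|\le C|F|_{3/2}.$$

*Proof.* The first part follows from Lemma 4 and the Lax–Milgram theorem. For the second, assume $|F|_{3/2}=1$.

**Step 1: a Fourier estimate.** On almost every $G_\omega$ we have $\eta=du$, with $u$ defined up to a constant. The gradient $U=\nabla\tilde u$ belongs to $L^2(\mathbb T)$, and is a limit of gradients of functions on $\mathbb T$. So $\hat U(0)=0$, and $\hat U(k)=i\hat u(k)\otimes k$ for some vectors $\hat u(k)$, $k\neq0$.

Let $F_j$ equal $F(e)$ on each edge $e$ of direction $\tau_j$, and let $P_j$ project onto $\tau_j^\perp$. In the sense of distributions, (6) reads
$$\sum_j\partial_j\big((P_j\partial_j\tilde u-F_j)\mu_j\big)=0.$$
By Lemma 2,
$$(\partial_j\tilde u)\mu_j=\partial_j(\tilde u\mu_j)=\rho_j\partial_j\tilde u+\partial_j^\perp(q_j\partial_j\tilde u)-\partial_j(q_j\partial_j^\perp\tilde u).$$
Only $U$ appears on the right, so we may mollify along orbits and take Fourier coefficients on $\mathbb T$. The matrix $\sum_j\rho_j(k\cdot\tau_j)^2P_j$ is at least $c|k|^2$, because there are at least three directions. Thus
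$$|\hat u(k)|\le C\sum_j\Big(|k|^{-1}|\widehat{F_j\mu_j}(k)|+|\widehat{q_jU}(k)|\Big). \tag{7}$$

To bound the first term, assign each half of an edge to its endpoint. By (1),
$$\widehat{F_j\mu_j}(k)=\int_{|s|\le C}\hat g_s(k)e^{-isk\cdot\tau_j}ds.$$
Here $g_s$ is $F_j(s\tau_j)$ if $s\tau_j$ lies on a half-edge at $0$, and is zero otherwise. We have $|g_s|_{3/2}\le C$. By equivariance under $-1$, the field $\int g_s\,ds$ is even. Write $e^{-isk\cdot\tau_j}=1+O(|k|)$. The third bound of Lemma 3 applies to the main term, and the second bound applies to the error. We get
$$[F_j\mu_j]_R\le CR^{-3/2}.$$

For the second term, assign each point of the plane to its nearest vertex. For $x$ in the Voronoi cell of $0$, the value $U(\omega+x)$ is a linear combination of nearby values of $\eta$, with bounded local coefficients. So (1) and Lemmas 2 and 3 give
$$[q_jU]_R\le C\min\{1,R^{-1/2}|\eta|_1\}.$$

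Summing (7) over dyadic shells, we obtain
$$\Big(\sum_{0<|k|\le1/R}|\hat u(k)|^2\Big)^{1/2}\le CR^{-1/2}+C\min\{1,R^{-1/2}|\eta|_1\}. \tag{8}$$
In particular $\hat u\in\ell^2$. So we can choose $u$ to be a field for which $\tilde u\in L^2(\mathbb T)$ has mean zero and $\|\tilde u\|\le C$. This choice is unique, hence equivariant.

**Step 2: dependence on distant lines.** Let $\phi\ge0$ be a smooth radial function of integral one supported in $B_1$, and put $\phi_s=s^{-2}\phi(\cdot/s)$. We claim that, for $0<\epsilon<1/2$ and $R$ large,
$$\delta_{5R}(\eta)\le C\epsilon\,\delta_R(\eta)+C\delta_R(F)+CR^{-1}\|\phi_{\epsilon R}*\tilde u\|, \tag{9}$$
with $C$ independent of $\epsilon$.

Take $\omega,\omega'$ in the same $4R$-cell. Their graphs agree in $B_{4R}$. Let $\psi$ and $F^\sharp$ be the differences between the two realizations of $u$ and of $F$. Then $(d\psi,F^\sharp)$ satisfies (6) in $B_{3R}$.

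Let $h$ be a cutoff equal to $1$ on $B_{R+r_0}$, supported in $B_{3R/2}$, with $|dh|\le C/R$. Test the equation with $h^2\psi$. Apply the identity
$$d\psi\cdot d(h^2\psi)=|d(h\psi)|^2-|dh|^2\,\psi(v)\cdot\psi(v')$$
to the normal components, and apply Lemma 4 to $h\psi$. This gives the Caccioppoli inequality
$$\sum_{B_R}|d\psi|^2\le C\sum_{B_{2R}}\big(|F^\sharp|^2+R^{-2}|\psi|^2\big).$$
The usual mollifier estimate gives
$$\sum_{B_{2R}}|\psi|^2\le C\epsilon^2R^2\sum_{B_{3R}}|d\psi|^2+C\int_{B_{3R}}|\phi_{\epsilon R}*\tilde\psi|^2.$$

Integrate both inequalities over $K\times K$ against $|K|^{-1}d\omega\,d\omega'$, and sum over the $4R$-cells $K$. By (1) and (2), the terms are estimated as follows.

- For a vertex $v\in B_R$, the set $K+v$ is a union of $5R$-cells. So $\sum_{B_R}|d\psi|^2$ integrates to at least $cR^2\delta_{5R}(\eta)^2$.
- For $v\in B_{3R}$, the two realizations of $E_R\eta$ agree at $v$. So $\sum_{B_{3R}}|d\psi|^2$ integrates to at most $CR^2\delta_R(\eta)^2$. Likewise, the $F^\sharp$ term integrates to at most $CR^2\delta_R(F)^2$.
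- The mollified term integrates to at most $CR^2\|\phi_{\epsilon R}*\tilde u\|^2$.

This proves (9).

**Step 3: iteration.** Fix $\epsilon$ so that $C\epsilon\le1/25$ in (9). Since $\|\tilde u\|\le C$, iterating (9) gives $|\eta|_1\le C$.

The right side of (8) is therefore $O(R^{-1/2})$. Since $\hat\phi$ decays rapidly, it follows that
$$\|\phi_s*\tilde u\|\le Cs^{-1/2}. \tag{10}$$
Iterating (9) once more gives $|\eta|_{3/2}\le C$.

**Step 4: $u$ is bounded.** For $s\ge r_0$ put $H_s=(\phi_s-\phi_{2s})*\tilde u$. This is the convolution of $U$ with a kernel of size $C/s$ supported in $B_{2s}$. It is therefore a linear expression in the values of $\eta$ within distance $Cs$.

Replace $\eta$ by $E_{Cs}\eta$ in this expression, and call the result $H_s'$. By (4), $|H_s-H_s'|\le Cs^{-1/2}$. By (10), it follows that $\|H_s'\|\le Cs^{-1/2}$.

The field $\omega\mapsto\|H_s'(\omega+\cdot)\|_{L^2(B_{r_0})}$ is $Cs$-local. Lemma 1 shows that $H_s'$, and hence $H_s$, has mean square at most $C/s$ on every disc of radius $2s$. Therefore
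$$\phi_s*\phi_s*\tilde u-\phi_{2s}*\phi_{2s}*\tilde u=(\phi_s+\phi_{2s})*H_s$$
is uniformly $O(s^{-1/2})$.

Sum over $s=2^nr_0$ and add $\tilde u-\phi_{r_0}*\phi_{r_0}*\tilde u$. By (10), this expresses $u$ as a uniformly convergent series of finite-range linear expressions in $\eta$. So $u$ is bounded and continuous. ∎

## 4. Construction of the surfaces

We use the bilinear form $\langle X,X\rangle=X_1^2+X_2^2-X_3^2$. A superscript $h$ denotes the first two components.

If $\Phi$ is holomorphic, $\Phi'\ne0$ and $\langle\Phi',\Phi'\rangle=0$, then
$$X=(\operatorname{Re}\Phi^h,\operatorname{Im}\Phi_3),\qquad Y=(\operatorname{Im}\Phi^h,-\operatorname{Re}\Phi_3)$$
are conjugate minimal immersions, and $\operatorname{Im}\Phi$ is the associated maximal surface. Our $\operatorname{Im}\Phi$ will collapse each boundary circle to a point at height $0$ or $\pi$. These points are the singularities of [M].

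### 4.1 The Jenkins–Serrin pieces

Put $\varepsilon_e=1$ if the face to the left of $e$ has colour $1$, and $\varepsilon_e=-1$ otherwise. These signs alternate around each vertex, and $\varepsilon_{\bar e}=-\varepsilon_e$.

At a vertex $v$, the vectors $\pi\tau_e$, in cyclic order, are the sides of a strictly convex equilateral polygon with an even number of sides. We use the following classical facts [JS, K]; see also [CT2].

> Over such a polygon there is a minimal graph with boundary values $\pm\infty$ alternately, unique up to vertical translation. It has an orientation-preserving conformal parametrization $Y$ on the unit disc, given by
> $$\Phi^0=-\sum_e(\tau_e,\varepsilon_e)\log(1-z/p_e^0),\qquad|p_e^0|=1.$$
> The form $d\Phi^0$ is null and has no zeros. The Gauss map is rational, and the normal is horizontal on the unit circle. The conjugate $X$ is half a period of a saddle tower. It maps the arc between consecutive punctures to a horizontal convex curve, whose total curvature is the interior angle at the corresponding corner of the polygon.

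We require that $z=0$ lie over the centre of the polygon. This fixes the $p_e^0$ up to a common rotation, which affects nothing below.

Let $S_v$ be the space of real lists $(\alpha_e)$ with $\sum\alpha_e=0$ and $\sum\alpha_ep_e^0=0$. It is the orthogonal complement of the infinitesimal Möbius motions of the punctures. Let $\Pi_v$ be the orthogonal projection onto it.

**Lemma 6.** *Move the punctures of $\Phi^0$ with angular velocities $(\alpha_e)\in S_v$. If $\langle d\Phi,d\Phi\rangle$ vanishes to first order, then $\alpha=0$.*

*Proof.* We use a Jacobi field argument in the style of Cosín and Ros [CR]. Let $n$ be the unit normal, and let a dot denote the first variation.

The map $\dot Y$ is harmonic and $\dot Y_z\cdot Y_z=0$. So $J=\dot Y\cdot n$ solves $\Delta J+|\nabla n|^2J=0$. It is bounded, because the poles of the variation are simple, with residues orthogonal to $n(p_e^0)$.

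The jumps of $Y^h$ are fixed, so $\dot Y^h$ equals a single constant on all boundary arcs. Subtract that constant. Then $J=0$ on the arcs, and its singularities at the punctures are removable.

The function $n_3$ solves the same Dirichlet problem and has one sign. It is therefore a first eigenfunction, and $J$ is a multiple of it. After also subtracting a vertical constant, we have $\dot Y=VY_z+\bar VY_{\bar z}$ for some function $V$.

The identity $\dot Y_z\cdot Y_z=0$ says that $V$ is holomorphic. Hence $V\Phi'=\dot\Phi+\text{const}$, so $V$ is holomorphic on the closed disc. Since $\dot Y^h=0$ on the arcs, $V$ is tangent to the circle. Thus $V$ is a Möbius vector field. Comparing residues gives $V(p_e^0)=-\dot p_e$, so $\alpha\in S_v\cap S_v^\perp=\{0\}$. ∎

### 4.2 The equations

Let $\mathcal H$ be the Hilbert space of series $f(x)=\sum_{n\ge1}f_nx^n$ with $f_n\in\mathbb R^3$ and $\sum4^n|f_n|^2<\infty$. The unknown $W=(\eta,\theta,s,\alpha,f)$ is an equivariant field with the following components:

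- $\eta\in\mathcal P$;
- $\theta_e\in\mathbb C$, with $\theta_{\bar e}=-\theta_e$ and $\operatorname{div}\theta=0$;
- $s_e=s_{\bar e}\in\mathbb R$;
- $(\alpha_e)\in S_v$ at each vertex $v$;
- $f_e\in\mathcal H$.

For a large parameter $L$ put
$$T_e=\tau_e+\theta_e,\qquad\nu_e=(T_e,\varepsilon_e),\qquad p_e=p_e^0e^{i\alpha_e},\qquad t_e=e^{-L(|e|+s_e)}.$$

Near $p_e$ use the coordinate $\xi_e=i\Lambda(p_e-z)/(p_e+z)$, which maps the unit disc onto the upper half-plane. Fix $\Lambda>8$ so large that, for small $W$, the discs $|\xi_e|\le8$ at each vertex are disjoint. Define
$$\Phi_v=\sum_e\big(-\nu_e\log(1-z/p_e)+f_e(1/\xi_e)\big).$$

Since $\sum\nu_e=0$, the form $d\Phi_v$ is holomorphic on the sphere minus the discs $|\xi_e|\le\frac12$, and it is real along the unit circle. For $\frac12<|\xi_e|<8$ we can write
$$\Phi_v=-\nu_e\log\xi_e+C_e+g_e(\xi_e)+f_e(1/\xi_e),\qquad g_e\in\mathcal H,$$
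$$\langle d\Phi_v,d\Phi_v\rangle=Q_e(\xi_e)\,(d\xi_e/\xi_e)^2,\qquad Q_e(\xi)=\sum_{n\in\mathbb Z}Q_{e,n}\xi^n.$$
Put $c_e=\operatorname{Re}C_e^h$. The quantities $c_e$, $g_e$, $Q_{e,0}$ and $Q_{e,1}$ are smooth functions of the value of $W$ at $v$, and they do not involve $L$.

We solve the system
$$e+\eta(e)-(|e|+s_e)T_e-L^{-1}(c_e-c_{\bar e})=0, \tag{11}$$
$$f_e(x)-g_{\bar e}(-t_ex)=0, \tag{12}$$
$$Q_{e,0}+Q_{\bar e,0}=0, \tag{13}$$
$$\Pi_v\big((Q_{e,1})_e\big)=0. \tag{14}$$

Exchanging the colours only changes the signs of third components. We store the third component of $f_e$ multiplied by $\varepsilon_e$, and treat (12) likewise. The system is then independent of the colouring. So it is an equivariant system for fields on $\Xi$.

**Proposition 7.** *For large $L$ the system has a solution with $|W|_{3/2}\le C/L$. Moreover $\eta=du$, where $u$ is continuous and equivariant, and $|u|\le C/L$.*

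*Proof.* If $L^{-1}$ and $t_e$ are replaced by zero, then $W=0$ is a solution. Let $\mathcal L$ be the linearization of this limit system at $0$. We solve $\mathcal LW=Z$ in the following order.

1. Equation (12) determines $f$.
2. When $f=0$ we have $Q_{e,0}=|T_e|^2-1$. So (13) determines $\tau_e\cdot\theta_e$.
3. The linearization of (11) is $\eta(e)-s_e\tau_e-|e|\theta_e$. Its normal part gives $\theta_e=|e|^{-1}P_e\eta(e)-F(e)$, where $F$ is known, antisymmetric and equivariant. The constraint $\operatorname{div}\theta=0$ is then (6), so Proposition 5 determines $\eta$ and $\theta$.
4. The tangential part of (11) determines $s$.
5. Equation (14) determines $\alpha$.

To justify the last step, vary $\alpha$ alone. The first variation of $\langle d\Phi_v,d\Phi_v\rangle$ has at most simple poles. Multiply it by Möbius vector fields and apply the residue theorem. This shows that $(\dot Q_{e,1})\in S_v$. If its projection vanishes, the variation is a holomorphic quadratic differential on the sphere, so it is zero. Lemma 6 then gives $\alpha=0$. Thus the relevant map $S_v\to S_v$ is invertible.

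There are finitely many vertex types. Hence $\mathcal L^{-1}$ is bounded both for $\|\cdot\|$ and for $|\cdot|_{3/2}$.

Write the full system as $\mathcal LW=\mathcal N(W)$. The value of $\mathcal N(W)$ at $v$ depends only on the $r_0$-patch and on the values of $W$ at $v$ and its neighbours. Where $|W|\le\delta$, this dependence has Lipschitz constant $\epsilon\le C(\delta+L^{-1})$. Here we use that the operator $g\mapsto g(-t_e\,\cdot)$ on $\mathcal H$ and its derivative in $s_e$ have norm $O(Le^{-cL})$. Also $\mathcal N(0)=O(1/L)$.

Averaging by $E_r$ preserves pointwise bounds and the linear constraints at each vertex. The field $\mathcal N(E_rW)$ is $(r+r_0)$-local. Hence
$$\delta_{r+r_0}(\mathcal N(W))\le C\epsilon\,\delta_r(W),\qquad|\mathcal N(W)|_{3/2}\le C/L+C\epsilon|W|_{3/2}.$$

Recall from (4) that $\sup|W|\le C|W|_{3/2}$. For a large constant $C_1$ and all large $L$, the map $\mathcal L^{-1}\mathcal N$ therefore preserves the ball $|W|_{3/2}\le C_1/L$. This ball is closed in $L^2$, and the map is an $L^2$ contraction on it. Its fixed point solves the system, and Proposition 5 supplies $u$. ∎

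### 4.3 Gluing

Fix a regular $\omega\in\mathbb T'$. For each vertex of $G_\omega$ take a closed unit disc, and remove the sets $|\xi_e|\le t_e/2$. For each edge, identify the half-annuli $t_e/2<|\xi|<2$ at its two ends by
$$\xi_e\xi_{\bar e}=-t_e.$$
This gives a connected bordered Riemann surface $\Sigma$, with one boundary circle for each face.

By (12), $\Phi_v$ extends across the neck as
$$\Phi_v=-\nu_e\log\xi_e+C_e+g_e(\xi_e)+g_{\bar e}(\xi_{\bar e}). \tag{15}$$
Since $\nu_{\bar e}=-\nu_e$, the forms $d\Phi_v$ agree on the necks. They define a holomorphic form $d\Phi$ on $\Sigma$ that is real along the boundary.

**The form $d\Phi$ is null for large $L$, uniformly in $\omega$.** Suppose this fails along a sequence $L\to\infty$. Divide $Q=\langle d\Phi,d\Phi\rangle$ by the finite positive number $\sup_e\max_{|\xi|=1}|Q_e|$. Choose an edge where the normalized maximum is at least $1/2$. Pass to a subsequence along which its initial vertex $v$ has a fixed type.

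Since $Q_e(\xi)=Q_{\bar e}(-t_e/\xi)$, the maximum principle gives $|Q_e|\le1$ on $t_e\le|\xi|\le1$. It also bounds $Q$ on the rest of the sphere at $v$. So a subsequence converges to a nonzero quadratic differential with at most double poles at the $p_e^0$.

We have $Q_{e,0}=Q_{\bar e,0}$, so (13) removes the double poles. The residue theorem and (14) remove the simple poles, as in the proof of Proposition 7. But the sphere has no nonzero holomorphic quadratic differential. This is a contradiction.

**The periods vanish.** On the piece at $v$ define
$$X^h=L\big(v+u(\omega+v)\big)+\operatorname{Re}\Phi_v^h.$$
By (15), the definitions from the two ends of $e$ agree exactly when
$$L(e+du(e))=c_e-c_{\bar e}-T_e\log t_e.$$
This is (11).

The boundary values of $\operatorname{Im}\Phi_{v,3}$ jump by $\pi\varepsilon_e$ across the neck $e$. Define $X_3=\operatorname{Im}\Phi_{v,3}+\text{const}$, choosing the constant so that $X_3$ equals $\pi$ times the colour on each boundary arc. These definitions also agree on the necks.

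Fix a small $\varrho>0$. Cut $\Sigma$ along the arcs $|\xi_e|=\varrho$ into vertex pieces and necks. On the necks, (15) gives
$$\xi_e\,d\Phi/d\xi_e=-\nu_e+O(\varrho). \tag{16}$$
On the vertex pieces, $\Phi_v\to\Phi^0$ smoothly as $L\to\infty$, uniformly in $v$ and $\omega$.

So $X$ is a minimal immersion. Its curvature is bounded, as one sees in the coordinate $z$ on vertex pieces and $\log\xi_e$ on necks. By (15) and Proposition 7, $X^h$ maps each piece to within bounded distance of the corresponding vertex or edge of $LG_\omega$. The bound does not depend on $L$.

### 4.4 Embeddedness

Consider the Gauss map $\gamma=d\Phi_3/(d\Phi_1+i\,d\Phi_2)$. By (16) and the convergence on vertex pieces, it is holomorphic on $\Sigma$. On $\partial\Sigma$ we have $|\gamma|=1$, because $d\Phi$ is real and null there.

In the interior of a Jenkins–Serrin piece,
$$|\gamma|<1,\qquad0<X_3<\pi. \tag{17}$$
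By Hopf's lemma, both $|\gamma|$ and $X_3$ have nonzero normal derivative along its boundary arcs. So for large $L$, (17) holds on the interiors of the cutting arcs. The maximum principle on each compact piece gives (17) throughout the interior of $\Sigma$. In particular, $X^h$ is a local diffeomorphism there.

By Hopf's lemma again, $\arg\gamma$ has nonzero derivative along each boundary circle. So $X^h$ maps that circle to a closed curve with nowhere vanishing curvature.

We compute its total curvature. A corner of the face with angle $\beta$ contributes $\pi-\beta+O(\varrho)+o(1)$. Each neck contributes $O(\varrho)$, by (16) and monotonicity. The face is convex with at most $2N$ corners, so the total is close to $2\pi$. Being a multiple of $2\pi$, it equals $2\pi$. The curve is therefore a strictly convex Jordan curve.

Near a boundary point use the conformal coordinate $s+it=\pm\Phi_3+\text{const}$, with the boundary at $t=0$. Write $\Gamma(s)=X^h(s,0)$, so that $|\Gamma'|=1$. The map $X^h$ is harmonic and even in $t$, so
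$$X^h(s,t)=\Gamma(s)-\tfrac12t^2\Gamma''(s)+O(t^4).$$
As a function of $(s,t^2)$, it is a local diffeomorphism onto the outer side of $\Gamma$.

Cap each boundary circle with the convex disc that its image bounds. Then $X^h$ extends to a proper local homeomorphism from a connected surface without boundary to $\mathbb C$. Such a map is a covering, hence a homeomorphism.

Thus $X(\Sigma)$ is a properly embedded graph in the slab $0\le x_3\le\pi$. It meets the two bounding planes orthogonally, and only along its boundary. Repeated reflection gives a connected, properly embedded minimal surface $M_\omega$ with bounded curvature.

## 5. Proof of the Theorem

Fix $L$ large. By construction,
$$M_{\omega+x}=M_\omega-(Lx,0).$$

Suppose regular points $\omega_n$ converge to a regular point $\omega$ in $\mathbb T'$. On larger and larger discs, their coloured arrangements agree with that of $\omega$ up to translations tending to zero. The fields $W$ and $u$ are continuous. Hence $M_{\omega_n}\to M_\omega$ smoothly on compact sets.

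Put $M=M_0$.

**(a)** All $N$ families have a line through the origin of $G_0$. Rotation by $\zeta$ moves each of the $2N$ sectors there by two places, so it preserves the colouring. By equivariance it preserves $M$. The reflection symmetries hold by construction.

If $(x,x_3)$ is a period of $M$, then so are $(x,-x_3)$ and $(2x,0)$. The horizontal periods form a closed group invariant under $\zeta$. If $x\ne0$, this group contains the dense set $2xO$, so it is all of $\mathbb C$. Then $M$ would be a union of horizontal planes, which it is not.

**(b)** The translation action of $\mathbb C$ on the compact torus $\mathbb T'$ has dense orbits. So the orbit of $0$ returns to any neighbourhood of $0$ at a relatively dense set of times. This orbit consists of regular points. Continuity of $\omega\mapsto M_\omega$ and vertical periodicity give (b).

**(c)** On $\mathbb T'\times\mathbb R/2\pi\mathbb Z$ consider
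$$\Psi(\omega,t)=\int_{M_\omega-(0,0,t)}\varphi\,dA.$$
This function is defined, bounded and continuous on the regular set. Its upper and lower semicontinuous envelopes agree on that set, which has full measure. So $\Psi$ lies between two trigonometric polynomials whose integrals differ by less than $\epsilon$.

Since $h(x,x_3)=\Psi(0+x/L,x_3)$, restriction to this dense orbit gives $P_\pm$. The group $\mathcal F$ is the image of the character group of the five-dimensional torus.

Finally, let $\varphi\ge0$ be a radial bump. Since $L$ is large and $M$ stays within bounded distance of $LG_0\times\mathbb R$, the vertical average of $\Psi$ vanishes on a nonempty open set of regular points. It is positive on another. So $h$ has a nonzero horizontal frequency $k$. By (a), all the $\zeta^mk$ are frequencies of $h$, and they generate a group of rank four. ∎
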